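# Optimal simulation of the stochastic heat equation with multiplicative white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the heat equation with multiplicative space-time white noise, Davie and Gaines showed that $N$ linear functionals of the noise cannot give a strong error below $N^{-1/6}$. We show that this barrier does not apply to simulating the law of the solution or to computing expectations. We construct a Milstein-type scheme of cost $N(\log N)^{O(1)}$ whose Wasserstein error, over the supremum norm, is $N^{-1/2+\delta}$ for any $\delta>0$. Its levels can be coupled at the same cost, so multilevel Monte Carlo integrates every Lipschitz functional to accuracy $\varepsilon$ at cost $\varepsilon^{-2-\delta}$. The previous bound for this class was $\varepsilon^{-6}$. Both new exponents are optimal. The results cover nonlinear elliptic coefficients and the parabolic Anderson model.

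## 1. Introduction

Let $W$ be space-time white noise on $[0,1]\times\mathbb T$, where $\mathbb T=\mathbb R/\mathbb Z$. Let $u$ be the mild Itô solution of
$$\partial_tu=\partial_x^2u+f(u)+\sigma(u)\dot W,\qquad u(0)=u_0. \tag{1}$$
Kruse [18] developed Milstein–Galerkin schemes with the aim of computing expectations $\mathbb E\Psi(u(1))$ cheaply by multilevel Monte Carlo (MLMC) [10]. We determine the optimal cost exponent of this problem for (1).

### Previous results

* **Multiplicative white noise.** With mesh $h$ and time step $h^2$, standard schemes have strong error $h^{1/2}$ (Gyöngy [11]). This is error $N^{-1/6}$ at cost $N$. For $f=0$ and $\sigma(u)=u$, Davie and Gaines [8, Theorem 3.1] proved that no method using $N$ fixed linear functionals of $W$ does better, even for $\int u(1,x)\,dx$. See [20] for related lower bounds.
* **Expectations.** With these schemes, MLMC costs $\varepsilon^{-6}$ for Lipschitz $\Psi$. For smooth $\Psi$, the known weak order is twice the strong order, under various hypotheses [1, 3]. The MLMC complexity theorem then gives $\varepsilon^{-4}$. Arbitrarily small losses in exponents are ignored here.
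* **Milstein and multi-index methods.** The Milstein schemes of [13, 17, 18] require a Hilbert–Schmidt diffusion coefficient, which excludes (1). The multi-index method of [12] excludes pointwise multiplicative noise.
* **Additive noise.** For constant $\sigma$, following the proposal of [16], the strong cost was reduced to $\varepsilon^{-3}$ in [9]. It was reduced to $\varepsilon^{-5/3}$ in [2] when the error is measured only at grid points. These methods sample a Gaussian stochastic convolution, which is unavailable for (1).

### New results

We assume that $u_0$ is deterministic and $\frac12$-Hölder, and that $f,\sigma\in C^3(\mathbb R)$ have bounded derivatives of orders $1,2,3$. We also assume one of the following:

* **(H1)** $\inf\sigma>0$.
* **(H2)** $f(0)=\sigma(0)=0$, $\min u_0>0$, and $\sigma(y)\ge c\min(y,1)$ for some $c>0$ and all $y>0$.

Condition (H2) includes the Davie–Gaines equation $\sigma(u)=u$.

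We charge unit cost for a real arithmetic operation, a comparison, an elementary function, a standard normal sample, a Fourier coefficient of $u_0$, or a value of $f,\sigma$ or their first two derivatives. Evaluating $\Psi$ at a trigonometric polynomial of degree $n$ costs $2n+1$.

**Theorem 1.** *Fix $p\ge2$ and $\delta>0$. For $L\ge2$ and $N=8^L$, there is an explicit algorithm of cost at most $CN(\log N)^c$ that produces a random trigonometric polynomial $U_L$ with the following properties.*

1. *The $U_L$ and $u$ can be realized on one probability space so that*
$$\big(\mathbb E\|u(1)-U_L\|_\infty^p\big)^{1/p}\le CN^{-1/2+\delta}.$$
2. *For $L\ge3$, the pair $(U_{L-1},U_L)$ can be sampled with this joint law at cost $CN(\log N)^c$.*
3. *For every $1$-Lipschitz $\Psi:C(\mathbb T)\to\mathbb R$, an MLMC estimator of cost $CN(\log N)^c$ approximates $\mathbb E\Psi(u(1))$ with root mean square error at most $CN^{-1/2+\delta}$.*

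For optimality we use the variable subspace model of [4]. An algorithm fixes nested finite-dimensional spaces $\mathcal X_i\subset C(\mathbb T)$ and pays $\min\{\dim\mathcal X_i:y\in\mathcal X_i\}$ to evaluate $\Psi(y)$. All other computation is free.

**Theorem 2.** *There is $c>0$ such that every subspace $\mathcal X\subset C(\mathbb T)$ of dimension at most $n$ satisfies*
$$\mathbb E\operatorname{dist}_{L^2}(u(1),\mathcal X)\ge cn^{-1/2}.$$
*In particular, every $\mathcal X$-valued sampler has Wasserstein error at least $cn^{-1/2}$. Every randomized adaptive quadrature algorithm of expected cost at most $n$ has mean error at least $cn^{-1/2}$ for some $1$-Lipschitz $\Psi$.*

We also show that the Davie–Gaines barrier is present for nonlinear equations covered by Theorem 1.

**Theorem 3.** *Suppose that $f=0$ and $\sigma'(u_0(x))\ne0$ for some $x$. There is $c>0$ such that, for all $n$, all deterministic $g_1,\dots,g_n\in L^2([0,1]\times\mathbb T)$ and all measurable $G$,*
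$$\Big\|\int u(1,x)\,dx-G\big(W(g_1),\dots,W(g_n)\big)\Big\|_{L^2(\Omega)}\ge cn^{-1/6}.$$

Theorems 1 and 3 are compatible. Our algorithm uses independent normal variables, but in the coupling with $u$ they are nonlinear functionals of $W$. The results are asymptotic, and the logarithmic factors in our construction are large and unoptimized.

### Method and credits

The law of $u$ depends only on the covariance of the noise term, which is multiplication by $a(u)=\sigma(u)^2$. We replace its usual square root $\sigma(u)$ by one built from the Haar basis of $L^2(a(u)\,dx)$. This has two effects.

First, oscillations of $a(u)$ below the mesh scale average out. After an explicit correction for their mean, the local error is $h^{3/2}$ instead of $h^{1/2}$. Second, only nested dyadic intervals interact in the Milstein term, so its iterated integrals can be approximated at almost linear cost. A mesh graded towards $t=1$ then gives the rate in the supremum norm.

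We follow Kruse [18] in separating stability from consistency and in measuring the residual after convolution with the semigroup. Changing the driving noise to improve an SDE approximation goes back to Cruzeiro, Malliavin and Thalmaier [5] and Davie [7]. Our dyadic construction is modelled on those of Lévy–Ciesielski and Komlós–Major–Tusnády. Han [14] uses a covariance factorization with negative-norm estimates for a different purpose, weak uniqueness. Section 5 uses the mild Itô formula in the sense of [6].

## 2. Changing the driving noise

### Conventions

In Sections 2–5 we assume that $f$ and $\sigma>0$ are $\Lambda$-Lipschitz and that, with $a=\sigma^2$ and some $A\ge1$,
$$a\ge1/A,\qquad |a^{(i)}|,\ |f^{(i)}|\le A\quad(0\le i\le3). \tag{2}$$
Section 6 removes (2) by truncation. For that purpose all bounds must be polynomial in $A$.

Fix $\gamma\in(0,1/6)$. We write $\|\cdot\|_p$ for the $L^p(\Omega)$ norm, and $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ for the norm and pairing of $L^2(\mathbb T)$. Further:

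* $X\preceq Y$ means $X\le C(AL)^cY$.
* $X=\mathcal O(r)$ means $\|X\|_p\preceq r$ for every $p\in[2,\infty)$.

The constants $C,c$ depend only on $p,\gamma,\Lambda,u_0$. By the Hölder and Minkowski inequalities, $\mathcal O$-bounds can be multiplied, summed and integrated. For an interval $J\subset[0,1)$, put $g[J]=\int_Jg$.

Let $S(\theta)$ be the heat semigroup, $k_\theta$ its kernel, and $k^x_\theta=k_\theta(x-\cdot)$. For $0<\theta\le2$,
$$|\partial_x^ik_\theta|\le C\theta^{-i/2}k_{2\theta}\ \ (i\le2),\qquad k_\theta\le C\theta^{-1/2},\qquad\int|y|^{1/2}k_\theta(y)\,dy\le C\theta^{1/4}, \tag{3}$$
where $|y|$ is the distance to $0$ on $\mathbb T$.

### Weighted Haar functions

Let $\mathcal D$ consist of the dyadic subintervals of $[0,1)$ and one extra index $*$, regarded as a second copy of $[0,1)$. Let $I^-,I^+$ be the halves of $I$. For a positive weight $m$ that is bounded and bounded away from zero, define
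$$\chi_I^m=|I|^{-1/2}\sum_\pm H_\pm\Big(\frac{m[I^-]}{|I|},\frac{m[I^+]}{|I|}\Big)1_{I^\pm},\qquad\psi_I^m=m\chi_I^m.$$
For $I\neq*$ we take $H_-(y,z)=\sqrt{z/(y(y+z))}$ and $H_+(y,z)=-H_-(z,y)$. For $I=*$ we take $H_\pm=(y+z)^{-1/2}$.

Direct computation gives $\int m(\chi_I^m)^2=1$, and $\psi_I^m[I]=0$ for $I\ne*$. Thus the $\chi_I^m$ are orthonormal in $L^2(m\,dx)$. They span the dyadic step functions, so they form a basis, and
$$\sum_I\langle\psi_I^m,\phi\rangle^2=\int m\phi^2. \tag{4}$$

Consequently the functions $\sigma(u(t))\chi_I^{a(u(t))}$ form an orthonormal basis of $L^2(\mathbb T)$. By Lévy's characterization,
$$\beta_I(t)=\int_0^t\big\langle\sigma(u(s))\chi_I^{a(u(s))},dW_s\big\rangle,\qquad I\in\mathcal D, \tag{5}$$
are independent Brownian motions in the filtration $(\mathcal F_t)$ of $W$. Expanding in this basis turns (1) into $u=\mathcal Pu$, where
$$(\mathcal Py)(t)=S(t)u_0+\int_0^tS(t-s)f(y(s))\,ds+\sum_I\int_0^tS(t-s)\psi_I^{a(y(s))}\,d\beta_I(s). \tag{6}$$
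This is the equation we discretize.

Write $D\psi_I^m(g)=\frac d{d\tau}\psi_I^{m+\tau g}|_{\tau=0}$. This function depends only on $g|_I$, is supported in $I$, and has integral zero if $I\ne*$.

**Lemma 4.** *Let $m,\tilde m$ take values in $[1/(2A),2A]$, and put $\Delta=\tilde m-m$. Let $J$ lie in one half of $I$, and put $|g|_{I,J}=|g[J]|+|g[I^-]|+|g[I^+]|$. Then:*

(a) $|\psi_I^m|\preceq|I|^{-1/2}$ *and* $|D\psi_I^m(g)|\preceq|I|^{-1/2}\sup_I|g|$.

(b) $|(\psi_I^{\tilde m}-\psi_I^m)[J]|\preceq|I|^{-1/2}\big(|\Delta[J]|+\frac{|J|}{|I|}(|\Delta[I^-]|+|\Delta[I^+]|)\big)$.

(c) $|(\psi_I^{\tilde m}-\psi_I^m-D\psi_I^m(g))[J]|\preceq|I|^{-1/2}\big(|\Delta-g|_{I,J}+|g|_{I,J}^2/|I|\big)$.

(d) $\|\psi_I^{\tilde m}-\psi_I^m\|_{L^1}\le12\|\sqrt{\tilde m}-\sqrt m\|_{L^2(I)}$.

*Proof.* We have $\psi_I^m[J]=|I|^{1/2}xH_\pm(y,z)$ with $(x,y,z)=(m[J],m[I^-],m[I^+])/|I|$. Here $0\le x\le2A|J|/|I|$ and $y,z\in[1/(4A),A]$. On this range, $H_\pm$ and its first two derivatives are $\preceq1$ in modulus. This gives (a) and (b).

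Taylor's formula gives (c) with $|\Delta|_{I,J}^2$ in place of $|g|_{I,J}^2$. To finish (c), use $|\Delta|_{I,J}\preceq|I|$ and
$$|\Delta|_{I,J}^2\le2|\Delta|_{I,J}|\Delta-g|_{I,J}+|g|_{I,J}^2.$$

For (d), let $q$ move along the segment from $\sqrt m$ to $\sqrt{\tilde m}$ in unit time. Put $s_\pm=\|q\|_{L^2(I^\pm)}$ and $r=\|\dot q\|_{L^2(I)}$. For $I\ne*$,
$$\psi_I^{q^2}=\mp\mu\,q^2/s_\pm^2\ \text{ on }I^\pm,\qquad \mu=\frac{s_-s_+}{(s_-^2+s_+^2)^{1/2}}\le\min(s_-,s_+).$$
We have $|\dot s_\pm|\le r$ and $|\dot\mu|\le2r$. In $L^1(I^\pm)$, the function $q^2/s_\pm^2$ has norm $1$ and its derivative has norm at most $4r/s_\pm$. Each half therefore contributes at most $6r$. For $I=*$, argue in the same way with $\psi_*^{q^2}=\|q\|\cdot q^2/\|q\|^2$. ∎

### Stochastic convolutions

Let $dM=F\,dt+\sum_I\Gamma_I\,d\beta_I$ have progressively measurable coefficients with
$$F(t,x)=\mathcal O(1),\qquad\sup_{\|\phi\|=1}\sum_I\langle\Gamma_I(t),\phi\rangle^2=\mathcal O(1). \tag{7}$$
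For progressive $\phi_s$ with $\|\phi_s\|=\mathcal O(r(s))$, the Burkholder–Davis–Gundy (BDG) inequality gives
$$\int\langle\phi_s,dM_s\rangle=\mathcal O\Big(\big(\textstyle\int r(s)^2ds\big)^{1/2}\Big). \tag{8}$$
Call an adapted continuous field $y$ *regular* if
$$y(t,x)=\mathcal O(1),\qquad y(t,x)-y(s,z)=\mathcal O(|t-s|^{1/4}+|x-z|^{1/2}).$$
By (8) and the usual $L^2$ bounds on heat kernel increments [22], the field $S(t)u_0+\int_0^tS(t-s)\,dM_s$ is regular. By (4), this applies to $\mathcal Py$ for every adapted continuous $y$, and in particular to $u$.

## 3. The scheme

### The mesh

Divide $[0,1]$ into the blocks $[1-8^{-i},1-8^{-i-1})$ for $0\le i\le2L-3$, and a last block $[1-8^{-i},1]$ with $i=2L-2$. On block $i$ use spatial mesh $h=2^{-L-i}$ and time step $h^2$. Each block consists of an integer number of steps, at least four.

Let $t_n$ be the time grid, and let $h(t)=h_n$ be the mesh on $[t_n,t_{n+1})$. Each block has at most $N$ space-time cells, and
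$$\sum_nh_n^{-1}\le2LN,\qquad\frac4N\le h\le N^{-1/3},\qquad h(s)^2\le4h(t)^2+(t-s)\quad(s\le t). \tag{9}$$
For the last inequality, either $h(s)\le2h(t)$, or $[s,t]$ contains the whole block following that of $s$. Also,
$$h(t)^3\le8(1-t)/N\ \text{ before the last block},\qquad h=4/N\ \text{ on the last block}. \tag{10}$$

Let $\Pi_n$ be the projection onto Fourier frequencies $|j|\le L/h_n$. Start from $X_0=\Pi_0u_0$.

### One step

Write $h=h_n$. A *cell* is a dyadic interval of length $h$. An index $I$ is *coarse* if $|I|>h$.

**Corrected coefficients.** Put $V_n=S(h^2)X_n$. On each cell $Q$ define the constants
$$v_n=\frac{V_n[Q]}h,\qquad\nu_n=\frac1h\int_Q(V_n-v_n)^2+\frac{h\,a(v_n)}{\sqrt{2\pi}},$$
$$b_n=b(v_n)+\tfrac12b''(v_n)\min(\nu_n,A^{-2}),\qquad b\in\{a,f\}. \tag{11}$$
By (2), $a_n$ takes values in $[1/(2A),2A]$.

**Milstein terms.** Let $\lfloor t\rfloor_K$ be the largest multiple of $h^3/|K|$ not exceeding $t$. For $t\in[t_n,t_{n+1})$ and coarse $I$, put
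$$Z_I(t)=\sum_{K\text{ coarse},\ K\cap I\ne\emptyset}\big(\beta_K(\lfloor t\rfloor_{I\cap K})-\beta_K(t_n)\big)\psi_K^{a_n}.$$
Put $Z_I=0$ for all other $I$. Define
$$\Gamma_I=\psi_I^{a_n}+D\psi_I^{a_n}\big(a'(v_n)Z_I\big),\qquad F=f_n+f'(v_n)Z_*,\qquad dM=F\,dt+\sum_I\Gamma_I\,d\beta_I. \tag{12}$$

**Update.** On a cell with left endpoint $x_Q$, write
$$e_j(s,x)=e^{-4\pi^2j^2(t_{n+1}-s)}\,e^{-2\pi\mathrm ij(x-x_Q)}\,e^{-2\pi\mathrm ijx_Q}.$$
Obtain $\tilde e_j$ by replacing the first two exponentials by their Taylor polynomials of degree $d=300L^2$. For $|j|\le L/h$, both exponents have nonpositive real part and modulus at most $4\pi^2L^2$. Since $(4\pi^2L^2)^d/d!\le e^{-L^2}$,
$$|e_j-\tilde e_j|\le3e^{-L^2}. \tag{13}$$
Let $X_{n+1}$ be the trigonometric polynomial with coefficients
$$\widehat X_{n+1}(j)=\widehat V_n(j)+\int_{t_n}^{t_{n+1}}\langle\tilde e_j(s),dM_s\rangle,\qquad|j|\le L/h, \tag{14}$$
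where the pairing is bilinear. The output $U_L$ is the last $X_n$.

### Cost

**Lemma 5.** *Both $U_L$ and the pair $(U_{L-1},U_L)$ driven by the same $\beta$ can be sampled exactly at cost $NL^{O(1)}$.*

*Proof.* The $\psi_K^1$ are the ordinary Haar functions. For a mean-zero function $q$ on a cell $Q$, put $B_q=\sum_{K\subset Q}\langle q,\psi_K^1\rangle\beta_K$. Step $n$ uses two kinds of input.

* **(I1)** For each coarse $I$ and each time substep of length $h^3/|I|$: the integrals $\int P\,d\beta_I$, where $P$ runs through the orthonormal Legendre polynomials of degree at most $d$ on that substep.
* **(I2)** For each cell $Q$: the integrals $\int P\,dB_q$, where $P$ runs through the corresponding polynomials on the whole step, and $q$ through the orthonormal Legendre polynomials on $Q$ of degrees $1,\dots,d$.

These are independent standard normal variables. Since $\sum_{I\text{ coarse}}1_I\le3L$, there are $L^{O(1)}/h$ of them.

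The cell averages of $V_n$ and $V_n^2$ are computed exactly by fast Fourier transforms (FFTs). This gives (11). To compute (14), it suffices to know
$$\int_{t_n}^{t_{n+1}}(t_{n+1}-s)^i\big\langle(\cdot-x_Q)^{i'}1_Q,dM_s\big\rangle,\qquad0\le i,i'\le d,$$
for every cell, and then to apply $(d+1)^2$ FFTs of length $1/h$.

For non-coarse $K$ we have $\Gamma_K=\sqrt{a_n}\,\psi_K^1$. The total contribution of these indices is therefore read off from (I2).

All remaining terms of (12) are constant on cells. Those without a factor $Z$ need only single integrals from (I1). For fixed $i$, the Milstein term of index $I$ integrates to
$$D\psi_I^{a_n}\Big(a'(v_n)\sum_Kc_{IK}\psi_K^{a_n}\Big),\qquad c_{IK}=\int_{t_n}^{t_{n+1}}(t_{n+1}-s)^i\big(\beta_K(\lfloor s\rfloor_{I\cap K})-\beta_K(t_n)\big)d\beta_I(s).$$
Once running sums of the single integrals are tabulated, $c_{IK}$ is a sum of $|I\cap K|/h$ products. The restriction of $\psi_K^{a_n}$ to $I$ occupies the same number of cells. Moreover,
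$$\sum_{I,K\text{ coarse}}|I\cap K|=\int\Big(\sum_{I\text{ coarse}}1_I\Big)^2\le9L^2.$$
Applying $D\psi_I^{a_n}$ costs $O(|I|/h)$. The drift term is handled in the same way. Thus one step costs $L^{O(1)}/h$, and (9) gives the total.

The grids of levels $L-1$ and $L$ are nested, their spatial mesh ratio is at most $8$, and $d$ increases with $L$. Re-expanding polynomials therefore writes each level $L-1$ input as a linear combination of $L^{O(1)}$ level $L$ inputs. For (I2), one first splits $q$ into ordinary Haar functions that are coarse at level $L$ and mean-zero polynomials on level $L$ cells. This samples the pair at the stated cost. ∎

## 4. Stability

For deterministic $\phi_s$, the BDG and Minkowski inequalities give
$$\Big\|\int\langle g,\phi_s\rangle ds+\sum_I\int\langle g_I,\phi_s\rangle d\beta_I\Big\|_p^2\le C\int\Big(\|\langle g,\phi_s\rangle\|_p^2+\sum_I\|\langle g_I,\phi_s\rangle\|_p^2\Big)ds. \tag{15}$$
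The next lemma bounds the right side using only integrals over intervals. It also covers the drift $g$, viewed as a family whose only nonzero index is $*$.

**Lemma 6.** *Let $\alpha\in(0,1]$. Let $g_I$ be random integrable functions supported in $I$, with $g_I[I]=0$ for $I\ne*$. Suppose that $\|g_I[J]\|_p\le|I|^{-1/2}|J|^\alpha$ for all intervals $J\subset I$. Then, for $0<\theta\le1$,*
$$\sum_I\|\langle g_I,k_\theta^x\rangle\|_p^2\le C_\alpha\theta^{\alpha-3/2}. \tag{16}$$
*If $\alpha<1/2$, then for every interval $J$,*
$$\sum_I\|\langle g_I,S(\theta)1_J\rangle\|_p^2\le C_\alpha|J|^{1+\alpha}\theta^{\alpha/2-1}. \tag{17}$$

*Proof.* Put $\ell=\sqrt\theta$. For $I\ne*$, integration by parts gives
$$\|\langle g_I,\phi\rangle\|_p\le|I|^{\alpha-1/2}\int_I|\phi'|. \tag{18}$$
If $|I|\ge\ell$, we can instead split $I$ into intervals with lengths in $[\ell/2,\ell]$ and integrate by parts on each. This gives
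$$\|\langle g_I,\phi\rangle\|_p\le C|I|^{-1/2}\ell^\alpha\int_I\Phi,\qquad\Phi=|\phi'|+|\phi|/\ell.$$
For $\phi=k_\theta^x$, (3) gives $\int\Phi\le C/\ell$ and $\Phi\le C/\ell^2$. Hence $\sum_{|I|=r}(\int_I\Phi)^2\le C\ell^{-2}\min(1,r/\ell)$. Summing over dyadic $r$ bounds the left side of (16) by
$$C\sum_{r<\ell}r^{2\alpha}\ell^{-3}+C\sum_{r\ge\ell}r^{-1}\ell^{2\alpha-2}\le C\ell^{2\alpha-3}.$$

For $\phi=S(\theta)1_J$ we have $|\phi|\le1$, $\int|\phi'|\le2$ and $|\phi'|\le C/\ell$. The index $*$ contributes at most $C$. By (18), the left side of (17) is therefore at most
$$C\sum_rr^{2\alpha-1}\min(1,r/\ell)\le C\theta^{\alpha-1/2}.$$
By (16) and Minkowski's inequality, it is also at most $C|J|^2\theta^{\alpha-3/2}$. Now use $\min(1,z)\le z^{(1+\alpha)/2}$ with $z=|J|^2/\theta$. ∎

**Lemma 7.** *Let $y,z$ be regular, and suppose that $(y-z)(s)[J]=\mathcal O(rs^{-1/4}|J|^{(1+\gamma)/2})$ for all $s,J$. Then $(\mathcal Py-\mathcal Pz)(t,x)=\mathcal O(rt^{-1/4})$.*

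*Proof.* Put $\alpha=(1+\gamma)/2$, and fix $s$ and $b\in\{a,f\}$. Write $b(y)-b(z)=B\,(y-z)$, where $B=\int_0^1b'(z+\tau(y-z))\,d\tau$. Then $B=\mathcal O(1)$ and $B(x)-B(x')=\mathcal O(|x-x'|^{1/2})$.

We use Young's argument. Bisect $J$ repeatedly into $2^i$ intervals $J'$ with left endpoints $x_{J'}$, and form $\sum_{J'}B(x_{J'})\,(y-z)[J']$. Consecutive sums differ by
$$\mathcal O\big(rs^{-1/4}2^i(2^{-i}|J|)^{\alpha+1/2}\big).$$
This is summable in $i$ because $\alpha>1/2$. Hence
$$(b(y)-b(z))[J]=\mathcal O(rs^{-1/4}|J|^\alpha).$$
By Lemma 4(b), the functions $\psi_I^{a(y)}-\psi_I^{a(z)}$ satisfy the same bound with an extra factor $|I|^{-1/2}$. Apply (15), (16) and
$$\int_0^t(t-s)^{\gamma/2-1}s^{-1/2}ds\le Ct^{-1/2}. \tag{19}$$
∎

**Proposition 8 (stability).** *Let $w$ be regular and $r\le1$. Suppose that the residual $R=\mathcal Pw-w$ satisfies, for all $t,J,x$,*
$$R(t)[J]=\mathcal O(rt^{-1/4}|J|^{(1+\gamma)/2}),\qquad R(1,x)=\mathcal O(r). \tag{20}$$
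*Then $u(1,x)-w(1,x)=\mathcal O(r^{1-\gamma})$.*

*Proof.* Put $\tilde w=\mathcal Pw$. Lemma 7, applied to $\tilde w$ and $w$, gives $(\mathcal P\tilde w-\tilde w)(t,x)=\mathcal O(rt^{-1/4})$.

If $g$ is supported in $I$, and has integral zero unless $I=*$, then (3) gives
$$\|S(\theta)g\|\le C\theta^{-1/4}\min(1,|I|\theta^{-1/2})\|g\|_{L^1}\le C|I|^{1/4}\theta^{-3/8}\|g\|_{L^1}.$$
By Lemma 4(d) and the Lipschitz bound on $\sigma$, it follows that
$$\sum_I\big\|S(\theta)\big(\psi_I^{a(u)}-\psi_I^{a(\tilde w)}\big)\big\|^2\le C\theta^{-3/4}\|u-\tilde w\|^2.$$

Let $E(t)=(\mathbb E\|u(t)-\tilde w(t)\|^p)^{2/p}$. Write $u-\tilde w=(\mathcal Pu-\mathcal P\tilde w)+(\mathcal P\tilde w-\tilde w)$ and apply BDG in $L^2(\mathbb T)$:
$$E(t)\le C\int_0^t(t-s)^{-3/4}E(s)\,ds+C(AL)^cr^2t^{-1/2}.$$
The constant in front of the integral does not depend on $A$ or $L$. The singular Gronwall lemma [15, Lemma 7.1.1] therefore gives $E(t)\preceq r^2t^{-1/2}$.

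Thus $(u-\tilde w)(t)[J]=\mathcal O(rt^{-1/4}|J|^{1/2})$. By regularity, this quantity is also $\mathcal O(|J|)$. Take the geometric mean of the two bounds with weights $1-\gamma$ and $\gamma$, and add $R$. This gives
$$(u-w)(t)[J]=\mathcal O\big(r^{1-\gamma}t^{-1/4}|J|^{(1+\gamma)/2}\big).$$
Finally, apply Lemma 7 to $u$ and $w$, and use $u-w=\mathcal Pu-\mathcal Pw+R$ at time $1$. ∎

## 5. Consistency

Let $M$ be given by (12), and define
$$w(t)=S(t)u_0+\int_0^tS(t-s)\,dM_s,\qquad q_t(\phi,\tilde\phi)=\sum_I\langle\Gamma_I(t),\phi\rangle\langle\Gamma_I(t),\tilde\phi\rangle.$$
The field $w$ is used only in the analysis. We will verify (20) for it.

**Lemma 9.** *The field $w$ is regular. For $t\in[t_n,t_{n+1})$, $h=h_n$ and $b\in\{a,f\}$, the following hold.*

(a) *The quantities $\max_I\|Z_I(t)\|_\infty$ and $\sup_{\|\phi\|=1}\big(\sum_I\langle\Gamma_I(t)-\psi_I^{a_n},\phi\rangle^2\big)^{1/2}$ are $\mathcal O(h^{1/2})$. Consequently,*
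$$q_t(\phi,\tilde\phi)=\int a_n\phi\tilde\phi+\mathcal O(h^{1/2})\|\phi\|\|\tilde\phi\|.$$

(b) *The supremum norms of $V_n-S(h^2)w(t_n)$ and $X_{n+1}-\Pi_nw(t_{n+1})$ are $\mathcal O(N^{-2})$.*

(c) *At each point, $V_n-w(t)$, $v_n-w(t)$ and $b_n-b(w(t))$ are $\mathcal O(h^{1/2})$, and $\nu_n=\mathcal O(h)$.*

*Proof.* (a) Given $\mathcal F_{t_n}$, the variable $Z_I(t,x)$ is centred Gaussian. Its variance is
$$\preceq h^2\sum_{K\ni x,\ K\text{ coarse}}|K|^{-1}\preceq h.$$
As $I$ and $x$ vary there are at most $N^2$ such variables, so their maximal modulus $\zeta$ is $\mathcal O(h^{1/2})$. By Lemma 4(a),
$$\sum_I\langle\Gamma_I-\psi_I^{a_n},\phi\rangle^2\preceq\zeta^2\sum_{I\text{ coarse}}\int_I\phi^2\le3L\zeta^2\|\phi\|^2.$$
Together with (4), this proves (a) and (7). Hence $w$ is regular.

(b) Put $\Pi_{-1}=\Pi_0$ and $\Delta_n=X_n-\Pi_{n-1}w(t_n)$, so that $\Delta_0=0$. Then
$$V_n-S(h^2)w(t_n)=S(h^2)\Delta_n-S(h^2)(1-\Pi_{n-1})w(t_n).$$
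Moreover, $\Delta_{n+1}$ equals $\Pi_n$ applied to this expression, plus the error from replacing $e_j$ by $\tilde e_j$.

Use the $\ell^1$ norm of the Fourier coefficients. It dominates the supremum norm, and $S$ and $\Pi_n$ are contractions for it. The last term of the display has only frequencies $|j|>L/(2h)$, so it is $\mathcal O(Ne^{-L^2})$. By (8) and (13), so is the Taylor error. Summing over at most $2LN$ steps proves (b).

(c) This follows from (b), the regularity of $w$, and (11). ∎

The next proposition is the central estimate.

**Proposition 10.** *Let $b\in\{a,f\}$, $0<t\in[t_n,t_{n+1})$ and $h=h_n$. For every coarse $I$ and every interval $J\subset I$,*
$$\big(b(w(t))-b_n-b'(v_n)Z_I(t)\big)[J]=\mathcal O(h^{3/2}t^{-1/4}), \tag{21}$$
$$\big(b'(v_n)Z_I(t)\big)[J]=\mathcal O(h|J|^{1/2}). \tag{22}$$

*Proof.* Write $t'=t_{n+1}$ and $v=v_n$. Put
$$\phi=1_Jb'(v),\qquad\lambda=\tfrac12b''(v)a(v),\qquad\kappa(\theta)=\|k_\theta\|^2=(8\pi\theta)^{-1/2}+O(1).$$

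*Step 1: Itô's formula.* For $T\in[t,t']$ and $s\le T$, put $\theta=T-s$ and
$$Y_s^T=S(\theta)w(s),\qquad\Phi_s^T=S(\theta)\big(1_Jb'(Y_s^T)\big),\qquad\Theta_s^T(x)=\tfrac12b''(Y_s^T(x))\,q_s(k_\theta^x,k_\theta^x).$$
For fixed $x$, the process $s\mapsto Y_s^T(x)$ is a semimartingale with differential $\langle k_{T-s}^x,dM_s\rangle$. Apply Itô's formula and integrate over $x\in J$, using the stochastic Fubini theorem. For $\tau\le T$,
$$b(Y_\tau^T)[J]=b(S(T)u_0)[J]+\int_0^\tau\langle\Phi_s^T,dM_s\rangle+\int_0^\tau\Theta_s^T[J]\,ds. \tag{23}$$

We estimate the integrands for $s<t$. Regularity, (3) and Lemma 9(c) give
$$Y_s^T(x)-v(x)=\mathcal O(h^{1/2}+\theta^{1/4}),\qquad\partial_TY_s^T(x)=\mathcal O(\theta^{-3/4}). \tag{24}$$
The function $g=1_Jb'(Y_s^T)$ satisfies $\|g(\cdot-y)-g\|=\mathcal O(|y|^{1/2})$. Hence $\|S(\theta)g-g\|=\mathcal O(\theta^{1/4})$ and $\|\partial_x^2S(\theta)g\|=\mathcal O(\theta^{-3/4})$. Combining these with (24),
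$$\|\Phi_s^T-\phi\|=\mathcal O(h^{1/2}+\theta^{1/4}),\qquad\|\partial_T\Phi_s^T\|=\mathcal O(\theta^{-3/4}). \tag{25}$$

By (9), $h(s)^{1/2}\le C(h^{1/2}+\theta^{1/4})$. If $s$ lies in step $n'$, Lemma 9(c) and regularity therefore give
$$a_{n'}(y)=a(v(x))+\mathcal O(h^{1/2}+\theta^{1/4}+|x-y|^{1/2}).$$
Insert this into Lemma 9(a) for the pairs $(k_\theta^x,k_\theta^x)$ and $(k_\theta^x,\partial_\theta k_\theta^x)$. Using (3) and (24), we obtain, at each point,
$$\begin{aligned}\Theta_s^T&=\lambda\kappa(\theta)+\theta^{-1/2}\mathcal O(h^{1/2}+\theta^{1/4}),\\ \partial_T\Theta_s^T&=\lambda\kappa'(\theta)+\theta^{-3/2}\mathcal O(h^{1/2}+\theta^{1/4}).\end{aligned} \tag{26}$$

*Step 2: noise after $t_n$.* Use (23) with $T=t$, between $\tau=t_n$ and $\tau=t$. By (8) and (25), replacing $\Phi_s^t$ by $\phi$ causes an error $\mathcal O(h^{3/2})$. The drift then contributes $\mathcal O(h^2)$. By Lemma 9(a), the terms $\Gamma_K-\psi_K^{a_n}$ contribute $\mathcal O(h^{3/2})$. With (26) this gives
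$$\big(b(w(t))-b(Y_{t_n}^t)\big)[J]=\Xi+\lambda[J]\int_0^{t-t_n}\kappa+\mathcal O(h^{3/2}), \tag{27}$$
where
$$\Xi=\sum_{K\in\mathcal D}\langle\psi_K^{a_n},\phi\rangle\big(\beta_K(t)-\beta_K(t_n)\big).$$

*Step 3: noise before $t_n$.* Take $\tau=t_n$ in (23), and subtract the formula for $T=t$ from that for $T=t'$. We treat the three terms in turn, using
$$\int_t^{t'}T^{-1/2}dT\le t^{-1/4}\int_0^{h^2}T^{-1/4}dT\le Ch^{3/2}t^{-1/4}. \tag{28}$$

For $y=S(T)u_0$ we have $|\partial_xy|\le CT^{-1/4}$. Integration by parts gives
$$\partial_T\,b(y)[J]=b'(y)\partial_xy\,\big|_{\partial J}-\int_Jb''(y)(\partial_xy)^2=\mathcal O(T^{-1/2}).$$
So the difference of the initial terms is controlled by (28).

By (25), $\|\Phi_s^{t'}-\Phi_s^t\|=\mathcal O\big(h^2(h^2+t-s)^{-3/4}\big)$. By (8), the integrals against $M$ therefore differ by $\mathcal O(h^{3/2})$.

For the last term, integrate the second line of (26) over $s\in[0,t_n]$ and $T\in[t,t']$. The remainder is
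$$\mathcal O\Big(\int_0^{h^2}\big(h^{1/2}\theta^{-1/2}+\theta^{-1/4}\big)d\theta\Big)=\mathcal O(h^{3/2}).$$
The main term is $\lambda[J]\int_t^{t'}(\kappa(T)-\kappa(T-t_n))\,dT$, and (28) controls its first part. Altogether,
$$\big(b(Y_{t_n}^{t'})-b(Y_{t_n}^t)\big)[J]=-\lambda[J]\int_{t-t_n}^{h^2}\kappa+\mathcal O(h^{3/2}t^{-1/4}). \tag{29}$$

*Step 4: the corrected coefficient.* Subtract (29) from (27). By Lemma 9(b), $Y_{t_n}^{t'}=V_n+\mathcal O(N^{-2})$. Also $\int_0^{h^2}\kappa=h/\sqrt{2\pi}+O(h^2)$. Thus
$$b(w(t))[J]=\Big(b(V_n)+\frac{h\lambda}{\sqrt{2\pi}}\Big)[J]+\Xi+\mathcal O(h^{3/2}t^{-1/4}).$$

On a full cell, expand $b(V_n)$ around $v$. The linear term has average zero, and the cubic remainder is $\mathcal O(h^{3/2})$. The clipping in (11) changes $\nu_n$ by at most $A^2\nu_n^2=\mathcal O(h^2)$. Hence the cell average of $b(V_n)+h\lambda/\sqrt{2\pi}$ is $b_n+\mathcal O(h^{3/2})$.

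At most two cells are cut by $J$. By Lemma 9(c), each causes an error $\mathcal O(h\cdot h^{1/2})$. Therefore
$$\big(b(w(t))-b_n\big)[J]=\Xi+\mathcal O(h^{3/2}t^{-1/4}). \tag{30}$$

*Step 5: the time substeps.* Given $\mathcal F_{t_n}$, the variable $\Xi-\langle Z_I(t),\phi\rangle$ is centred Gaussian with variance at most
$$\sum_{K\cap I\ne\emptyset}\min\Big(h^2,\frac{h^3}{|I\cap K|}\Big)\langle\psi_K^{a_n},\phi\rangle^2. \tag{31}$$
By (4), the indices $K\supset I$ contribute $\preceq h^3|J|/|I|\le h^3$.

Now fix a dyadic length $r<|I|$ and consider $|K|=r$. If $K\subset J$, then $\phi(x)-\phi(y)=\mathcal O(r^{1/2})$ for $x,y\in K$. Indeed, this difference is zero when $r\le h$, and otherwise Lemma 9(c) and regularity apply. Since $\psi_K^{a_n}$ has integral zero, $\langle\psi_K^{a_n},\phi\rangle=\mathcal O(r)$. At most two other intervals $K$ of length $r$ meet $J$, and for them the pairing is $\mathcal O(r^{1/2})$. Hence
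$$\sum_{|K|=r}\langle\psi_K^{a_n},\phi\rangle^2=\mathcal O(r).$$
Since $\sum_r\min(h^2r,h^3)\le CLh^3$, the variance (31) is $\mathcal O(h^3)$. Together with (30), this proves (21).

Finally, $\langle Z_I(t),\phi\rangle$ is conditionally centred Gaussian with variance at most $h^2\int a_n\phi^2\preceq h^2|J|$. This proves (22). ∎

**Proposition 11.** *Under (2), $\|u(1)-U_L\|_\infty=\mathcal O(N^{-1/2+3\gamma})$.*

*Proof.* The residual $R=\mathcal Pw-w$ is the heat convolution of $g\,ds+\sum_Ig_I\,d\beta_I$, where $g=f(w)-F$ and $g_I=\psi_I^{a(w)}-\Gamma_I$. Let $h=h(s)$ and $J\subset I$. Split $J$ at the midpoint of $I$ if necessary.

Lemma 4(a,b) and Lemma 9 give $g_I(s)[J]=\mathcal O(|I|^{-1/2}h^{1/2}|J|)$. If $|J|>h$, then $I$ is coarse, and Lemma 4(c) with (21) and (22) gives $g_I(s)[J]=\mathcal O(|I|^{-1/2}h^{3/2}s^{-1/4})$. Hence, for every $\alpha\in(0,1]$,
$$g_I(s)[J]=\mathcal O\big(s^{-1/4}h(s)^{3/2-\alpha}|I|^{-1/2}|J|^\alpha\big). \tag{32}$$
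By Lemma 9 and (21) with $b=f$ and $I=*$, the drift $g$ satisfies the same bound with $|I|=1$.

Put $r=N^{-1/2+\gamma}$ and take $\alpha=\gamma$. Since $h^{3/2-\gamma}\le r$, the estimates (15), (17) and (19) give the first condition in (20).

For $R(1,x)$ use (15) and (16), with $\theta=1-s$. Before the last block take $\alpha=\gamma$. By (10), the squared norm of this part is
$$\preceq\int_0^1(1-\theta)^{-1/2}(\theta/N)^{1-2\gamma/3}\theta^{\gamma-3/2}d\theta\le Cr^2.$$
On the last block take $\alpha=1$. There $h=4/N$, and the squared norm is $\preceq\int_0^{4h^2}h\theta^{-1/2}d\theta\le CN^{-2}$. This proves the second condition in (20).

Proposition 8 now gives $u(1,x)-w(1,x)=\mathcal O(N^{-1/2+2\gamma})$. Using moments of order at least $1/\gamma$, the maximum over $N$ equally spaced points is $\mathcal O(N^{-1/2+3\gamma})$. By Kolmogorov's criterion, the $C^{1/2-\gamma}$ norms of $u(1)$ and $w(1)$ are $\mathcal O(1)$. So the same bound holds for $\|u(1)-w(1)\|_\infty$.

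The last projection $\Pi$ has degree $LN/4$. The Jackson–Lebesgue estimate for Fourier sums gives $\|w(1)-\Pi w(1)\|_\infty=\mathcal O(N^{-1/2+\gamma})$. Lemma 9(b) completes the proof. ∎

## 6. Proof of Theorem 1

We return to the assumptions of Section 1.

**A tail bound.** For $\rho\ge1$, let $\Omega_\rho$ be the event that $1/\rho\le\sigma(u)\le\rho$ and $|f(u)|\le\rho$ on all of $[0,1]\times\mathbb T$. We claim that
$$\mathbb P(\Omega_\rho^c)\le C_q\rho^{-q}\quad\text{for every }q. \tag{33}$$
All moments of $\sup|u|$ are finite, so only the lower bound on $\sigma(u)$ under (H2) needs proof. We use Mueller's argument [19] and the comparison principle [19, 21]: for Lipschitz coefficients, solutions with the same noise and ordered initial data remain ordered.

Extend $u$ to all positive times. Let $T_j$ be the first time at which $\min_xu$ equals $y_j=2^{-j}\min u_0$. After $T_j$, the solution dominates the one restarted from the constant $y_j$. Divided by $y_j$, the latter starts from $1$ and has coefficients $f(y_j\,\cdot)/y_j$ and $\sigma(y_j\,\cdot)/y_j$. These vanish at zero and have Lipschitz constants independent of $j$. Its Hölder norms on a unit time interval therefore have moments bounded uniformly in $j$.

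Thus, on $\{T_j<\infty\}$, the conditional probability that $T_{j+1}-T_j\le s$ tends to zero as $s\to0$, uniformly in $j$. For each $q$ we can therefore choose $\mu$ such that
$$\mathbb E\big[e^{-\mu(T_{j+1}-T_j)}\mid\mathcal F_{T_j}\big]\le2^{-q}.$$
It follows that $\mathbb P(T_j\le1)\le e^\mu2^{-qj}$, which proves (33).

In particular, $\sigma(u)>0$ everywhere almost surely. So (5) defines Brownian motions $\beta$ for the original equation.

**Truncation.** Choose explicit $1$-Lipschitz, piecewise polynomial $C^3$ functions $\omega_1,\omega_2$ such that:

* $\omega_1$ is the identity on $[1/\rho,\rho]$ and takes values in $[1/(2\rho),2\rho]$;
* $\omega_2$ is the identity on $[-\rho,\rho]$ and takes values in $[-2\rho,2\rho]$;
* their derivatives up to order three are bounded by $C\rho^2$.

The coefficients $\omega_1\circ\sigma$ and $\omega_2\circ f$ satisfy (2) with $A=C\rho^3$ and with $\Lambda$ independent of $\rho$.

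We may assume $\delta<1$. Take $\gamma=\delta/6$ and $\rho=N^\eta$. Choose $\eta>0$ so small that the factor $(AL)^c$ in Proposition 11, for the given $p$, is at most $CN^{\delta/2}$. Define $U_L$ as the output of the scheme with the truncated coefficients, driven by $\beta$.

Let $u^\rho$ solve the truncated equation with the same $W$, and let $\beta^\rho$ be its Brownian motions (5). By uniqueness and the locality of stochastic integrals, $u^\rho=u$ and $\beta^\rho=\beta$ on $\Omega_\rho$. Proposition 11 therefore bounds the error on $\Omega_\rho$ by $CN^{-1/2+\delta}$ in $L^p(\Omega)$.

Since $\beta$ and $\beta^\rho$ have the same law, Proposition 11 also shows that the $L^{2p}(\Omega)$ norm of $\|U_L\|_\infty$ grows at most polynomially in $N$. The Cauchy–Schwarz inequality and (33) make the error on $\Omega_\rho^c$ smaller than any power of $1/N$. This proves part 1. Lemma 5 gives the cost bound and part 2.

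**MLMC.** For $2\le l\le L$, average $8^{L-l}$ independent copies of $\Psi(U_l)-\Psi(U_{l-1})$, with the convention $\Psi(U_1)=0$. Sum these averages, using independent samples for different $l$. By part 1, the bias is at most $CN^{-1/2+\delta}$ and the variance is at most
$$C\sum_{l=2}^L8^{l-L}\,8^{-l(1-2\delta)}\le CN^{-1+2\delta}.$$
Each level costs $NL^{O(1)}$. This proves part 3. ∎

## 7. Lower bounds

### Proof of Theorem 2

By monotonicity it suffices to consider large $n$. Put $\theta=n^{-2}$ and $s=1-\theta$, and write
$$u(1)=S(\theta)u(s)+G+R,\qquad G=\int_s^1S(1-t)\sigma(u(s))\,dW_t.$$
The temporal regularity of $u$ gives $\mathbb E\|R\|^2\le C\theta$, so $\mathbb E\|R\|\le C/n$.

Given $\mathcal F_s$, the variable $G$ is centred Gaussian. By (33), $\min_x\sigma(u(s,x))\ge c$ with probability at least $1/2$. On that event, the covariance of $G$ dominates
$$c^2\int_0^\theta S(2t)\,dt\ge c'n^{-2}\Pi,$$
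where $\Pi$ projects onto the $2n+1$ frequencies $|j|\le n$. Let $P$ be the orthogonal projection onto $\mathcal X^\perp$. Then $\operatorname{tr}(P\Pi)\ge n+1$, so $\mathbb E[\|PG\|^2\mid\mathcal F_s]\ge c'/n$ on this event.

For a centred Gaussian vector $\xi$ in a Hilbert space and any fixed $y$,
$$\mathbb E\|y+\xi\|\ge\mathbb E\|\xi\|\ge(\mathbb E\|\xi\|^2/3)^{1/2}.$$
The first inequality follows from symmetry, and the second from $\mathbb E\|\xi\|^4\le3(\mathbb E\|\xi\|^2)^2$. Hence $\mathbb E\|Pu(1)\|\ge cn^{-1/2}-C/n$. This proves the distance bound, and with it the Wasserstein bound.

For quadrature, run the algorithm on $\Psi=0$. With probability at least $1/2$ its cost is at most $2n$. All its evaluation points then lie in $\mathcal X$, the largest $\mathcal X_i$ of dimension at most $2n$ (or $\{0\}$ if there is none). On this event it returns the same value for both $1$-Lipschitz functionals $\pm\operatorname{dist}_{L^2}(\cdot,\mathcal X)$. Their expectations differ by at least $cn^{-1/2}$, which proves the claim. ∎

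### Proof of Theorem 3

Again it suffices to consider large $n$. Since $f=0$,
$$U:=\int u(1,x)\,dx-\int u_0=\iint\sigma(u)\,dW.$$
Define a Hilbert–Schmidt operator $\mathcal K$ on $L^2([0,1]\times\mathbb T)$ by $\langle g,\mathcal Kg'\rangle=\mathbb E[U\,W(g)W(g')]$. The second Wiener chaos component of $U$ has kernel $\mathcal K/2$. Conditioning on $W(g_1),\dots,W(g_n)$ preserves each chaos and replaces $\mathcal K$ by $P\mathcal KP$, where $P$ projects onto the span of the $g_i$. The error is therefore at least $2^{-1/2}\|\mathcal K-P\mathcal KP\|_{\rm HS}$. We bound the distance from $\mathcal K$ to operators of rank at most $n$.

The function $\mu(z)=\mathbb E(\sigma\sigma')(u(z))$ is continuous and is nonzero at some point $(0,x)$. So $|\mu|\ge c$ on a rectangle. For $h=c_1n^{-1/3}$ with $c_1$ small, this rectangle contains $2n$ disjoint boxes $z_i+(0,h^2)\times(0,h)$.

Fix $\zeta\in C_c^\infty((0,1)^2)$ with $\|(\partial_t+\partial_x^2)\zeta\|_{L^2}=1$. Put
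$$\zeta_i(z_i+(t,x))=h^{1/2}\zeta(t/h^2,x/h),\qquad\xi_i=-(\partial_t+\partial_x^2)\zeta_i.$$
The $\xi_i$ are orthonormal and have integral zero. Moreover,
$$\|\xi_i\|_{L^1}\le h^{3/2},\qquad\|\zeta_i\|_{L^2}\le Ch^2,\qquad\langle\xi_j,\zeta_i\rangle=c_0h^2\delta_{ij},\quad c_0=\|\partial_x\zeta\|_{L^2}^2>0.$$

Put $\Xi_i=\iint\sigma(u)\xi_i$. On box $i$ we have $\|u(z)-u(z_i)\|_4\le Ch^{1/2}$. The weak form of (1) gives $\iint u\xi_i=\iint\zeta_i\sigma(u)\,dW$. Taylor's formula therefore yields, in $L^2(\Omega)$,
$$\Xi_i=\sigma'(u(z_i))\iint u\xi_i+O(h^{5/2})=(\sigma\sigma')(u(z_i))\,W(\zeta_i)+O(h^{5/2}).$$
Itô's product rule and isometry give
$$\langle\xi_j,\mathcal K\xi_i\rangle=\mathbb E[W(\xi_j)\Xi_i]+\mathbb E[W(\xi_i)\Xi_j].$$

Apply Itô's isometry to the main term of $\Xi_i$ and Bessel's inequality to its remainder. The $2n\times2n$ matrix above then equals $\operatorname{diag}(2c_0h^2\mu(z_i))$ plus a matrix of Hilbert–Schmidt norm $O(\sqrt n\,h^{5/2})$. Its distance from matrices of rank at most $n$ is thus at least
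$$\sqrt n\,(ch^2-Ch^{5/2})\ge c'n^{-1/6}.$$
Compression increases neither rank nor Hilbert–Schmidt norm, so the same bound holds for $\mathcal K$. ∎
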